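\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\fin}{\mathrm{fin}}

\title[Formation of the condensate in the thermodynamic limit]
{Dimension-decaying processes as the thermodynamic limit of zero-range processes with aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain the scaling limit which describes how the condensate is formed, in the thermodynamic limit and in every dimension, for attractive zero-range processes on the torus in which entire piles may also jump. The class contains the chipping model of Majumdar, Krishnamurthy and Barma, whose stationary states are not known explicitly.

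For $d\ge2$ the ranked masses of the piles converge to a dimension-decaying process on an infinite simplex. Its coordinates merge as in Kingman's coalescent, and they evaporate, until absorbed at zero, at a speed determined by the surrounding fluid. For $d=1$ the hydrodynamic limit exists for every initial profile, and it is in general random. It solves a free boundary problem which couples a nonlinear diffusion to coalescing Brownian condensates.

The proofs rest on an $H^{-1}$ energy in which the contribution of the large piles cancels.
\end{abstract}

\maketitle

\section{Introduction}

A conservative particle system condenses if, above a critical density, a positive fraction of its mass gathers on one site. The standard example is the zero-range process with rates $1+b/n$ \cite{GSS,EH}. The slow motion of its condensate is understood on a fixed set of sites \cite{BL} and, for large $b$, in the thermodynamic limit \cite{AGL}.

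A different question is how the condensate comes to exist. On a fixed set of sites, a fluid regime \cite{ABCJ} is followed by a diffusive one. Beltr\'an, Jara and Landim \cite{BJL} and Beltr\'an, Choi and Landim \cite{BCL26} proved that for $b\ge1$ the occupation fractions then converge to a diffusion on a simplex, which is absorbed by smaller and smaller faces until it reaches a vertex. They call it dimension-decaying.

The physical problem is posed in the thermodynamic limit, where the density is fixed and the volume diverges \cite{GSS,EH}. Two features appear which are absent on a fixed set. The large piles exchange mass through a fluid that carries a positive fraction of the particles, and they have to emerge from a state in which no site is distinguished. The rigorous results closest to this problem concern the inclusion process with a vanishing diffusion parameter, on the complete graph \cite{CGG} or on a ring with finitely many condensates \cite{KL}. In those regimes the fluid carries no mass.

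In this article we solve the problem for zero-range processes with aggregation. A particle leaves a pile of size $n$ at a bounded non-decreasing rate $g(n)$, and the whole pile jumps at rate one. For $g(n)=w\mathbf 1\{n>0\}$ this is the chipping model of Majumdar, Krishnamurthy and Barma \cite{MKB}; see also \cite{KR}. It is a basic example of condensation without reversibility and without a known stationary state. Rajesh and Majumdar \cite{RM} found an exact identity for its two-point function. From it they derived the critical density $\sqrt{1+w}-1$, assuming a second moment bound in the fluid phase. As noted in \cite{RCG}, monotone condensing systems of this kind had been studied at a heuristic level.

We find two limits. For $d\ge2$, on the time-scale at which two random walks meet, the ranked masses converge to a coalescent with evaporation (Theorem \ref{thm:high}). This is a counterpart, at fixed density, of the main theorem of \cite{BCL26}. For $d=1$ the condensates and the fluid evolve on the same time-scale. The law of large numbers then fails, although the dynamics is local, homogeneous and attractive, and the hydrodynamic equation is replaced by a stochastic free boundary problem (Theorem \ref{thm:one}). Starting from a flat supercritical profile, the excess mass follows Kingman's coalescent if $d\ge2$ and Arratia's flow if $d=1$.

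The method is to construct the expected macroscopic evolution from the same clocks that move the piles, and to compare it with the particle system in $H^{-1}$. The use of this norm in hydrodynamics is classical \cite{FS}, and the cancellation which makes it effective here is the one behind the identity of \cite{RM}. We combine it with an inequality for stationary states which needs only a first moment, and with a one-block estimate in the spirit of \cite{GPV}. The coupling arguments follow Liggett \cite{Lig} and Andjel \cite{And}. The limits of coalescing random walks are due to Arratia \cite{Arr} and Cox \cite{Cox}; see also \cite{BCL19}.

Monotonicity of $g$ is essential to our proofs. They apply to rates proportional to $1+b/n$ with $-1<b\le0$, for any positive rate of aggregation, but not to the decreasing rates of \cite{BCL26}.

\section{Model and Main Results}

Let $\Lambda=(\bb Z/L\bb Z)^d$ and $V=L^d$. Write $x\sim y$ for nearest neighbors, $e_x$ for the indicator of $x$, and $\Delta h(x)=\frac1{2d}\sum_{y\sim x}[h(y)-h(x)]$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm.

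\subsection*{Zero-range process with aggregation}

Fix a non-decreasing function $g\colon\bb N\to\bb R_+$ with $g(0)=0$ and $w:=\lim_n g(n)\in(0,\infty)$. Let $\eta(t)$ be the Markov chain on $\bb N^\Lambda$ with generator
\[
\mc LF(\eta)=\frac1{2d}\sum_x\sum_{y\sim x}\Big\{g(\eta_x)\big[F(\eta-e_x+e_y)-F(\eta)\big]+F(\eta-\eta_xe_x+\eta_xe_y)-F(\eta)\Big\}.
\]
Any other positive rate of aggregation reduces to this one by a change of time. The same formula defines a process on $\bb Z^d$, whose stationary states give the coefficients of the limits.

\begin{proposition}\label{prop:eos}
There is a unique $\rho_c\in(0,w/2]$ with the following properties. For each $\alpha\in[0,\rho_c]$, the process on $\bb Z^d$ has exactly one stationary state $\nu_\alpha$ which is invariant and ergodic under translations and has density $\alpha$. The function $\varphi(\alpha):=E_{\nu_\alpha}[g(\eta_0)]$ is non-decreasing and $w$-Lipschitz, and
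\[
\kappa(\alpha):=w-2\alpha-\varphi(\alpha)
\]
vanishes at $\rho_c$. If $g(n)=wn/(n-b)$ for $n\ge1$, where $b\le0$, then, with $\beta=1-b$,
\[
\varphi(\alpha)=\frac{\alpha(w-\alpha)}{\beta+\alpha},\qquad \rho_c=\sqrt{\beta^2+\beta w}-\beta .
\]
\end{proposition}

For $b=0$ these are the formulas of \cite{MKB,RM}. Note that $\kappa>0$ on $[0,\rho_c)$. We set $\Phi(\alpha):=\alpha+\varphi(\alpha)$.

In the theorems below, $\rho>0$ is fixed and the process starts from a configuration $\eta^L$ with $N$ particles, where $N/V\to\rho$ as $L\to\infty$.

\subsection*{A dimension-decaying coalescent}

Let $d\ge2$. Consider the compact subset of $\ell^2$
\[
\Sigma_\rho:=\Big\{s_1\ge s_2\ge\dots\ge0:\ \sum_is_i\le\rho\Big\},\qquad v(s):=\rho-\sum_is_i .
\]
The coordinates are the masses of the condensates, and $v(s)$ is the density of the remaining particles. Let $\Sigma^{\fin}_\rho$ be the set of points with finitely many positive coordinates and with $v(s)\le\rho_c$. For $s\in\Sigma_\rho^{\fin}$, let $\bb P_s$ be the law of the process $S_t$ which starts from $s$, is kept in decreasing order, and obeys two rules:
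\begin{itemize}
\item each pair of positive coordinates is replaced by its sum at rate one;
\item each positive coordinate decreases at speed $\kappa(v(S_t))/2$, and is absorbed at zero.
\end{itemize}
The process stays in $\Sigma^{\fin}_\rho$ because $\kappa$ is Lipschitz and vanishes at $\rho_c$.

Let $G$ be the Green function of the torus, defined by $-\Delta G=e_0-1/V$ and $\sum_xG(x)=0$. Set
\[
k:=G/G(0),\qquad \theta:=V\,G(0)/2 .
\]
Then $|k|\le1$, and $\theta$ is the mean meeting time of two independent stationary walks. We recall the standard estimates
\begin{equation}\label{eq:green}
|G(x)|\le C(1+|x|)^{2-d}\quad(d\ge3),\qquad G(x)=\frac2\pi\log\frac L{1+|x|}+O(1)\quad(d=2).
\end{equation}
One has $\theta\sim\pi^{-1}L^2\log L$ for $d=2$ and $\theta\sim L^d/(2\gamma_d)$ for $d\ge3$, where $\gamma_d$ is the escape probability of the simple random walk \cite{BCL19}.

Denote by $S^L_t\in\ell^2$ the decreasing rearrangement of $(\eta_x(t\theta)/V)_{x\in\Lambda}$, completed with zeros. To rule out macroscopic mergers at time $0^+$, we assume that
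\begin{equation}\label{eq:sep}
\lim_{L\to\infty}\frac1{V^2}\sum_{x\ne y}|k(x-y)|\,\eta^L_x\eta^L_y=0 .
\end{equation}
By \eqref{eq:green}, for $d\ge3$ this holds whenever the distances between piles of order $V$ diverge. In particular it holds if there is no such pile. For every $d\ge2$ it holds if $\|\eta^L\|^2=O(V)$.

\begin{theorem}\label{thm:high}
Let $d\ge2$. The map $s\mapsto\bb P_s$ has a unique continuous extension from $\Sigma_\rho^{\fin}$ to $\Sigma_\rho$, with values in the probability measures on $D(\bb R_+,\ell^2)$. If $S^L_0\to s\in\Sigma_\rho$ and \eqref{eq:sep} holds, then the law of $S^L$ converges to $\bb P_s$. The convergence is in the Skorokhod topology if $d\ge3$, and in $L^2_{\rm loc}(\bb R_+,\ell^2)$ if $d=2$.
\end{theorem}

\subsection*{A random hydrodynamic limit}

Let $d=1$ and $\bb T=\bb R/\bb Z$. The empirical measure is
\[
\pi^L_t:=\frac1L\sum_x\eta_x(tL^2)\,\delta_{x/L}.
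\]
Let $\mc M_\rho$ be the space of positive measures of mass $\rho$ on $\bb T$, with the weak topology. Let $\mc M^{\fin}_\rho$ be the dense subset of measures
\begin{equation}\label{eq:mufin}
\mu=v_0(u)\,du+\sum_{i=1}^nm^i_0\,\delta_{u_i},\qquad 0\le v_0\le\rho_c,\quad m_0^i\ge0,\quad n\ge0 .
\end{equation}

\begin{definition}\label{def:sol}
Let $X^1,\dots,X^n$ be coalescing standard Brownian motions on $\bb T$ starting from $u_1,\dots,u_n$. A solution of the free boundary problem starting from $\mu$ is a continuous $\mc M_\rho$-valued process $\pi_t$, adapted to $X$, such that:
\begin{enumerate}
\item[(i)] for all $t$, $\pi_t=v_t\,du+\sum_im^i_t\,\delta_{X^i_t}$, with $0\le v_t\le\rho_c$ and $m^i_t\ge0$;
\item[(ii)] almost surely, for almost every $t$, the function $v_t$ is continuous and equals $\rho_c$ at each atom of $\pi_t$;
\item[(iii)] for every smooth $h$,
\[
\langle\pi_t,h\rangle=\langle\mu,h\rangle+\frac12\int_0^t\langle\pi_r+\varphi(v_r),h''\rangle\,dr+\sum_i\int_0^tm^i_r\,h'(X^i_r)\,dX^i_r .
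\]
\end{enumerate}
\end{definition}

The way an atom is shared among labels which have coalesced does not affect (iii). Between the condensates the fluid solves $\partial_tv=\frac12\partial_u^2\Phi(v)$. Each condensate holds the fluid at the critical density at its position, and supplies the mass required for this until it is exhausted.

\begin{theorem}\label{thm:one}
Let $d=1$. For each $\mu\in\mc M_\rho^{\fin}$ the free boundary problem has a pathwise unique solution. Its law $\bb Q_\mu$ extends continuously to all $\mu\in\mc M_\rho$. If $\pi^L_0\to\mu\in\mc M_\rho$, then the law of $\pi^L$ converges to $\bb Q_\mu$ in the Skorokhod topology.
\end{theorem}

\subsection*{Homogeneous initial states}

\begin{corollary}\label{cor:flat}
Let $\rho>\rho_c$. If $d\ge2$ and $\|\eta^L\|^2=O(V)$, the limit of $S^L$ is $\rho-\rho_c$ times the process of ranked block frequencies of Kingman's coalescent. If $d=1$ and $\pi^L_0\to\rho\,du$, the limit of $\pi^L$ is $\rho_c\,du+(\rho-\rho_c)\lambda_t$, where $\lambda_t$ is the image of Lebesgue measure under Arratia's flow on $\bb T$.
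\end{corollary}

\begin{remark}
Both limits are Markov processes. From any initial state, they have finitely many condensates at every positive time, and this number never increases (Proposition \ref{prop:add}). For $d\ge2$, in the setting of the corollary, the limit is reduced to one condensate at a time distributed as a sum of independent exponential variables with rates $\binom j2$, $j\ge2$.
\end{remark}

\noindent{\bf Organization:} Section \ref{sec:energy} introduces the energy. Section \ref{sec:stat} proves Proposition \ref{prop:eos} and the one-block estimate. Sections \ref{sec:high} and \ref{sec:one} contain the proofs of the two theorems. The corollary is proved in Section \ref{sec:add}.

\section{The energy}\label{sec:energy}

We construct all processes from Poisson arrows. Each oriented edge $(x,y)$ carries \emph{pile arrows} at rate $1/2d$, which move the whole content of $x$ to $y$. It also carries \emph{particle arrows} at rate $w/2d$, with independent marks uniform in $(0,w)$. Such an arrow moves one particle if its mark is at most $g(\eta_x)$. The paths which follow the pile arrows are coalescing simple random walks of rate one.

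For $\zeta\in\bb R^\Lambda$, let $\bar\zeta=V^{-1}\sum_x\zeta_x$ and
\[
H(\zeta):=\sum_{x,y}G(x-y)\,\zeta_x\zeta_y\ \ge\ \tfrac12\|\zeta-\bar\zeta\|^2 .
\]
The inequality holds because the spectrum of $-\Delta$ lies in $[0,2]$. By the equation for $G$, for every $a\in\bb R$,
\begin{equation}\label{eq:jump}
\frac1{2d}\sum_{y\sim x}\big[H(\zeta-ae_x+ae_y)-H(\zeta)\big]=-2a(\zeta_x-\bar\zeta)+2a^2\Big(1-\frac1V\Big).
\end{equation}
For a pile arrow $a=\zeta_x$, and the two quadratic terms almost cancel. Summing over $x$, the pile arrows contribute
\begin{equation}\label{eq:pile}
2V\bar\zeta^{\,2}-\frac2V\|\zeta\|^2
\end{equation}
to the drift of $H$.

\begin{lemma}\label{lem:contr}
Let $\eta,\eta'$ be driven by the same arrows and have the same number of particles. With $\zeta=\eta-\eta'$, the process $H(\zeta(t))+\frac2V\int_0^t\|\zeta(r)\|^2dr$ is a supermartingale.
\end{lemma}

\begin{proof}
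Here $\bar\zeta=0$, and \eqref{eq:pile} accounts for the pile arrows. Since $g$ is monotone, a particle arrow from $x$ which changes $\zeta$ moves the amount $a=\operatorname{sign}\zeta_x\neq0$. The right-hand side of \eqref{eq:jump} is then at most $2-2|\zeta_x|\le0$.
\end{proof}

\begin{lemma}\label{lem:drift}
Let $\chi\in\bb R_+^\Lambda$ be moved by the pile arrows and not by the particle arrows. Let $\zeta=\eta-\chi$ and $r=\bar\zeta$. The contribution of all arrows to the drift of $H(\zeta)/2V$ is at most
\[
r^2-wr+\frac1V\sum_x\big\{\eta_x[w-g(\eta_x)]+(1+r)g(\eta_x)\big\}-\frac{\|\zeta\|^2}{V^2}.
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:pile} for the pile arrows. By \eqref{eq:jump} with $a=1$, the particle arrows contribute at most $V^{-1}\sum_xg(\eta_x)(1+r-\zeta_x)$. Finally, $-g\zeta_x=\zeta_x(w-g)-w\zeta_x\le\eta_x(w-g)-w\zeta_x$.
\end{proof}

We shall use the following consequence of optional stopping. Let $Y\ge0$, and let $A,B$ be non-decreasing processes starting from $0$. If $Y+B-A$ is a supermartingale, then
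\begin{equation}\label{eq:max}
\max\Big\{\delta\,P\big[\sup_{t\le T}Y_t>\delta\big],\ E[B_T]\Big\}\le E[Y_0+A_T].
\end{equation}

\section{The stationary states}\label{sec:stat}

On $\bb Z^d$, the edges which carry an arrow during a short time interval form finite clusters. The arrows therefore define the process from any configuration, and its semigroup maps bounded local functions to uniform limits of such functions.

Let $\mc I$ be the set of translation invariant stationary states with finite density. Consider the process on $\Lambda$ with $N=O(V)$, and average its law over translations and over a time interval of diverging length. The periodic extensions of these averages are tight. By the locality just described, their limit points belong to $\mc I$.

Let $R(\eta)$ be the spatial density of $\eta$. If $\eta(0)$ is ergodic under translations, so is $\eta(t)$, being a factor of the product of an ergodic field and an i.i.d.\ field. It has the same mean, by the mass transport principle. By ergodic decomposition, $R(\eta(t))=R(\eta(0))$ a.s.\ for every translation invariant initial law with finite density.

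\subsection{Ordering}

\begin{lemma}\label{lem:order}
Under a translation invariant stationary law with finite densities for two copies driven by the same arrows, almost surely $\eta\le\eta'$ or $\eta'\le\eta$.
\end{lemma}

\begin{proof}
Let $\zeta=\eta-\eta'$. No arrow from $x$ to $y$ increases $|\zeta_x|+|\zeta_y|$, and a pile arrow decreases it if $\zeta_x\zeta_y<0$. The drift of $|\zeta_0|$ has mean zero, by truncation and dominated convergence. Translation invariance then gives $P[\zeta_x\zeta_y<0]=0$ for $x\sim y$.

Suppose that this probability is positive for some pair, and choose such a pair at minimal graph distance. Let $z\sim x$ be closer to $y$. By minimality, $\zeta_z=0$ a.s.\ on $\{\zeta_x\zeta_y<0\}$. With positive probability, the only arrow touching $\{x,y,z\}$ before time one is a pile arrow from $x$ to $z$. By stationarity $P[\zeta_z\zeta_y<0]>0$, which contradicts minimality.
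\end{proof}

Let $\mc R$ be the set of $\alpha$ such that $R=\alpha$ a.s.\ under some element of $\mc I$.

\begin{lemma}\label{lem:class}
For $\alpha\in\mc R$ this element, denoted by $\nu_\alpha$, is unique and ergodic under translations. It increases stochastically with $\alpha$. Every element of $\mc I$ is a mixture of the $\nu_\alpha$.
\end{lemma}

\begin{proof}
The last assertion follows by conditioning on the conserved quantity $R$.

Take two elements of $\mc I$ with $R=\alpha$ and $R=\alpha'\ge\alpha$. Start two copies independently from them and use the same arrows. Lemma \ref{lem:order} applies to every Ces\`aro limit of the joint law. On the invariant event $\{\eta'\le\eta\}$, the field $\eta-\eta'$ is non-negative with density $\alpha-\alpha'\le0$, so it vanishes. Thus $\eta\le\eta'$ a.s. This proves monotonicity and uniqueness.

Now let $\alpha=\alpha'$, so that all these limits are carried by the diagonal. Let $F$ be a bounded local function and $\bar F$ its spatial average. The variable $\bar F(\eta(t))$ is determined by the ergodic component of $\eta(0)$. Hence $\bar F(\eta(t))$ and $\bar F(\eta'(t))$ are independent, each with the law of $\bar F$ under $\nu_\alpha$. Their $L^1$ distance is at most $E|F(\eta(t))-F(\eta'(t))|$, which tends to zero in Ces\`aro mean. So $\bar F$ is a.s.\ constant.
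\end{proof}

Define $\varphi,\Phi,\kappa$ on $\mc R$ by the formulas of Section 2. The ordered coupling shows that $0\le\varphi(\alpha')-\varphi(\alpha)\le w(\alpha'-\alpha)$ for $\alpha\le\alpha'$. Set
\[
A(\alpha):=E_{\nu_\alpha}\big[\eta_0(w-g(\eta_0))+g(\eta_0)\big].
\]

\subsection{The two-point inequality}

\begin{lemma}\label{lem:two}
For every $\alpha\in\mc R$, $A(\alpha)\le\alpha\,[w-\Phi(\alpha)]$. In particular, $\mc R\subset[0,w]$.
\end{lemma}

\begin{proof}
No second moment is available, so we truncate. For an integer $M\geq1$, let $\zeta=\eta\wedge M$, $g_x=g(\eta_x)$ and
\[
c_M(x):=\tfrac12E\big[\zeta_0(\zeta_x+g_x)+\zeta_x(\zeta_0+g_0)\big]-e_0(x)\,E[\zeta_0^2+g_0].
\]
Suppose for a moment that a pile arrow from $y$ to $z$ moved exactly $\zeta_y$ units of $\zeta$, and that a particle jump moved exactly one unit. The drift of $\zeta_x$ would be $\Delta(\zeta+g)(x)$. The covariation of $\zeta_0$ and $\zeta_x$ would have mean rate $-2E[\zeta_0^2+g_0]\,\Delta e_0(x)$. The mean drift of $\zeta_0\zeta_x$ would therefore be $2\Delta c_M(x)$.

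The true jumps differ from these as follows. A pile arrow destroys $(\zeta_y+\zeta_z-M)_+$ units. A particle jump creates one unit if $\eta_y>M$, and destroys one if $\eta_z\ge M$. The mean rate of creation per site is at most $wP[\eta_0>M]$. By stationarity of $E\zeta_0$, it equals the mean rate of destruction. Each unit created or destroyed changes $\zeta_0\zeta_x$ by at most $4M$, and only units at $0$ or $x$ matter. Since the true mean drift vanishes,
\[
|\Delta c_M(x)|\le CM\,P[\eta_0>M]\longrightarrow0\qquad(M\to\infty).
\]

The functions $c_M$ are non-negative and increase to a function $c\colon\bb Z^d\to[0,\infty]$, with
\[
c(0)=E[(\eta_0-1)g_0]=w\alpha-A(\alpha).
\]
Let $\mc P=I+\Delta$. By monotone convergence $\mc Pc=c$, so that $c(0)\ge\mc P^nc_M(0)$ for all $n,M$. Average over $n$. Since $\mc P^ne_0(0)\to0$, the mean ergodic theorem gives $c(0)\ge E[\zeta_0]\,E[\zeta_0+g_0]$. Let $M\to\infty$ to obtain the inequality. The last assertion follows from $A\ge0$.
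\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eos}]
Fix any $\rho>0$ and let $N=\lfloor\rho V\rfloor$. On the torus, take a translation invariant stationary law of $(\eta,X)$, where $X$ follows the pile arrows. Let $\int\nu_\alpha\,\lambda(d\alpha)$ be a limit point of the laws of $\eta$. By Fatou's lemma, $\bar\alpha:=\int\alpha\,d\lambda\le\rho$.

For $r<\rho$, apply Lemma \ref{lem:drift} with $\chi=(N-rV)e_X$. The mean drift is zero. Since $n(w-g(n))=o(n)$, we may pass to the limit. With Lemma \ref{lem:two} we get
\begin{equation}\label{eq:quad}
0\le\int\big\{r^2-wr+A(\alpha)+r\varphi(\alpha)\big\}\,d\lambda\le\int(r-\alpha)\big(r+\Phi(\alpha)-w\big)\,d\lambda .
\end{equation}
By continuity this holds for all $r\le\rho$. At $r=\bar\alpha$ the right-hand side equals $-\operatorname{Cov}_\lambda(\alpha,\Phi(\alpha))\le-\operatorname{Var}_\lambda(\alpha)$. Hence $\lambda$ is a point mass at some $\alpha\le\rho$, and equality holds in Lemma \ref{lem:two} for this $\alpha$.

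Now \eqref{eq:quad} reads $(r-\alpha)(r-\alpha-\kappa(\alpha))\ge0$ for $r\le\rho$. Letting $r\uparrow\alpha$ gives $\kappa(\alpha)\ge0$. If $\alpha<\rho$, letting $r\downarrow\alpha$ gives $\kappa(\alpha)=0$.

The choice $\rho>w$ shows that $\kappa$ has a zero $\rho_c\in\mc R$. It is unique because $\kappa$ is strictly decreasing, and clearly $0<\rho_c\le w/2$. If $\rho\le\rho_c$, the case $\alpha<\rho$ is impossible, so $\alpha=\rho$. Thus $[0,\rho_c]\subset\mc R$, and equality holds in Lemma \ref{lem:two} on this interval.

For $g(n)=wn/(n-b)$ one has $n(w-g(n))=-bg(n)$. Then $A=\beta\varphi$, and the equality yields the explicit formulas.
\end{proof}

\subsection{A one-block estimate}

For $n\in\bb N$ and $v\in[0,\rho_c]$, let
\[
f(n,v):=n[w-g(n)]+(1+v)g(n)-n\kappa(v)-v\Phi(v).
\]
By Lemma \ref{lem:two}, for every $\alpha\in\mc R$,
\begin{equation}\label{eq:sign}
E_{\nu_\alpha}[f(\eta_0,v)]\le-(\alpha-v)\big(\Phi(\alpha)-\Phi(v)\big)\le0 .
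\end{equation}

\begin{lemma}\label{lem:block}
Let $N=O(V)$ and $T_L\to\infty$. Let $v_x(t)\in[0,\rho_c]$ and $q_x(t)\in[0,1]$ be random fields. Assume that $\max_{x\sim y}|v_x(t)-v_y(t)|$ and $V^{-1}\sum_xq_x(t)$ are bounded, for $t\le T_L$, by a deterministic sequence which tends to zero. Then
\[
\lim_{L\to\infty}E\,\frac1{T_L}\int_0^{T_L}\Big(\frac1V\sum_x\big\{f(\eta_x,v_x)+\kappa(v_x)\eta_xq_x\big\}\Big)_+dt=0 .
\]
\end{lemma}

\begin{proof}
Passing to a subsequence, assume that the space-time average of the law of $\eta$ converges to $\nu=\int\nu_\alpha\,d\lambda$. Since $0\le\kappa\le w$ and $0\le q\le1$,
\[
f(n,v)+\kappa(v)nq\le f(n\wedge M,v)+C[w-g(M)]\,n+wMq .
\]
For a cube $B\subset\bb Z^d$, consider the bounded local function
\[
W_{M,B}(\eta):=\sup_{0\le v\le\rho_c}\Big(\frac1{|B|}\sum_{y\in B}f(\eta_y\wedge M,v)\Big)_+ .
\]
The field $v_x$ is asymptotically constant on translates of $B$. The upper limit in the statement is therefore at most $E_\nu[W_{M,B}]+C[w-g(M)]$.

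The function $f$ is a finite sum of functions of $n$ multiplied by bounded functions of $v$. By the ergodic theorem, as $B\uparrow\bb Z^d$,
\[
E_\nu[W_{M,B}]\longrightarrow\int\sup_v\big(E_{\nu_\alpha}f(\eta_0\wedge M,v)\big)_+\,d\lambda .
\]
By \eqref{eq:sign}, this is at most $CE_\nu[\eta_0\mathbf 1\{\eta_0>M\}]$. Let $M\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:high}}\label{sec:high}

We first extend the limit process to $\Sigma_\rho$. We then prove convergence when the initial state consists of finitely many piles. Lemma \ref{lem:contr} gives the general case.

\subsection{The limit process}

Let $\Pi_t$ be Kingman's coalescent on $\{1,2,\dots\}$ \cite{Kin}. For $s\in\Sigma^{\fin}_\rho$, put the mass $s_i$ on the integer $i$. Add the masses when blocks merge, and let positive masses decrease at speed $\kappa(v)/2$. The ranked masses have law $\bb P_s$. This couples all initial states.

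\begin{lemma}\label{lem:limit}
In this coupling, $P[\sup_{t\ge0}\|S_t-S'_t\|^2>\delta]\le\|s-s'\|^2/\delta$.
\end{lemma}

\begin{proof}
Let $m_B,m'_B$ be the two masses of a block $B$, and let $z_B=m_B-m_B'$. Then $\sum_Bz_B=v'-v$. Mergers contribute $(v-v')^2-\|z\|^2$ to the drift of $\|z\|^2$. As $\kappa\ge0$, evaporation contributes
\[
-\sum_Bz_B\big[\kappa(v)\mathbf 1\{m_B>0\}-\kappa(v')\mathbf 1\{m'_B>0\}\big]\le-[\kappa(v)-\kappa(v')]\sum_Bz_B\le-2(v-v')^2 .
\]
Hence $\|z\|^2$ is a supermartingale. Ranking does not increase $\ell^2$ distances, so \eqref{eq:max} completes the proof.
\end{proof}

For $s\in\Sigma_\rho$, define $s^{(n)}\in\Sigma^{\fin}_\rho$ by keeping $s_1,\dots,s_n$, adding $n$ equal coordinates which bring the sum to $\rho$, and ranking. Since $\sum_{i>n}s_i^2\le\rho^2/n$, we have $\|s^{(n)}-s\|^2\le2\rho^2/n$. Thus $\Sigma_\rho^{\fin}$ is dense. By Lemma \ref{lem:limit}, the coupled processes extend to all $s\in\Sigma_\rho$, and the bound of the lemma persists. This proves the first assertion of the theorem.

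\subsection{Finitely many piles}

Let $\ell=L/\log L$. By \eqref{eq:green},
\begin{equation}\label{eq:far}
\max_{|x|\ge\ell}|k(x)|\to0,\qquad\text{and hence}\qquad \frac1V\sum_x|k(x)|\to0 .
\end{equation}
Recall that the mixing time of the walk is $O(L^2)=o(\theta)$. The next lemma is a version of a result of Cox \cite{Cox}. We include a proof because we need to know which pair meets.

\begin{lemma}\label{lem:meet}
Let $X^1,\dots,X^n$ be independent walks with $k(X^i_0-X^j_0)\to0$ for $i\ne j$. Their pairwise first meeting times, divided by $\theta$, converge to independent exponential variables of mean one.
\end{lemma}

\begin{proof}
Let $Z=X^i-X^j$, and let $\tau$ be its hitting time of $0$. Since $2\Delta k=1/\theta$ away from the origin, $k(Z_{t\wedge\tau})-(t\wedge\tau)/\theta$ is a martingale. Fix $\delta>0$. By mixing and \eqref{eq:far}, $E|k(Z_{\delta\theta})|\to0$. Therefore
\begin{equation}\label{eq:hit}
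P[\tau\le\delta\theta]=E[\tau\wedge\delta\theta]/\theta+o(1)=\delta+O(\delta^2)+o(1).
\end{equation}
This holds for the given starting points, and also for independent uniform ones.

In the uniform case, the initial differences of two distinct pairs are independent. Let $\mathsf R$ be the number of sites visited by $Z$ up to time $\delta\theta$. Conditioning on the increments and using the Schwarz inequality, the probability that both pairs meet by this time is at most $E[\mathsf R^2]/V^2$. By the strong Markov property, $E[\mathsf R^2]\le2E[\mathsf R]^2$. Since $E[\mathsf R]/V=P[\tau\le\delta\theta]$, that probability is $O(\delta^2)+o(1)$.

Divide time into intervals of length $\delta\theta$. From each, remove an initial part whose length is much larger than $L^2$ and much smaller than $\theta$. By \eqref{eq:hit}, a given removed part contains no meeting with high probability. The trajectories on any fixed number of the remaining parts are asymptotically independent, with uniform starting points. On each part, a prescribed pair meets alone with probability $\delta+O(\delta^2)+o(1)$, and several pairs meet with probability $O(\delta^2)+o(1)$. Let $L\to\infty$ and then $\delta\to0$.
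\end{proof}

Assume in this subsection that $\eta^L$ consists of $n$ piles, at sites $z_i$ with $k(z_i-z_j)\to0$ for $i\neq j$, and that $S_0^L\to s$. Define $\chi(t)\in\bb R_+^\Lambda$ as follows. It starts from $\eta^L$ and is moved by the pile arrows. Each of its positive coordinates decreases at speed $\kappa(v)/G(0)$, where
\[
v(t):=\frac1V\Big(N-\sum_x\chi_x(t)\Big)\in[0,\rho_c].
\]
With mass measured in units of $V$ and time in units of $\theta$, this speed is $\kappa(v)/2$.

Coalescing walks can be built from independent ones by letting the higher label follow the lower after they meet. By Lemma \ref{lem:meet}, their partition converges to Kingman's coalescent. Between mergers the rescaled masses have the form $(m_B-a(t))_+$, where $a$ solves a Lipschitz differential equation. They thus depend continuously on the initial masses and on the merger times, as long as these times are distinct. It follows that
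\begin{equation}\label{eq:chiconv}
\text{the law of the ranked process $\chi(t\theta)/V$ converges to $\bb P_s$ in $D(\bb R_+,\ell^2)$.}
\end{equation}

Introduce the seminorm $[\zeta]^2:=H(\zeta)/(2V\theta)=V^{-2}\sum_{x,y}k(x-y)\zeta_x\zeta_y$.

\begin{proposition}\label{prop:comp}
Let $\zeta=\eta-\chi$. For every $T>0$, both $\sup_{t\le T}[\zeta(t\theta)]$ and $V^{-2}\int_0^T\|\zeta(t\theta)\|^2dt$ tend to zero in probability.
\end{proposition}

\begin{proof}
We have $\zeta(0)=0$ and $\bar\zeta=v$. Since $\Phi(v)+\kappa(v)=w-v$, the bound of Lemma \ref{lem:drift} equals
\[
\frac1V\sum_x\big\{f(\eta_x,v)+\kappa(v)\chi_x\big\}-\frac{\|\zeta\|^2}{V^2}.
\]
Let $Q_x=\sum_{z:\chi_z>0}k(x-z)$. Evaporation adds $\kappa(v)V^{-1}\sum_x\zeta_xQ_x$ to the drift of $H(\zeta)/2V$. The drift of $t\mapsto[\zeta(t\theta)]^2$ is therefore at most
\begin{equation}\label{eq:master}
\frac1V\sum_x\big\{f(\eta_x,v)+\kappa(v)\eta_xQ_x\big\}+\frac{\kappa(v)}V\sum_x\chi_x(1-Q_x)-\frac{\|\zeta\|^2}{V^2}.
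\end{equation}

Let $q=(Q\vee0)\wedge1$. Suppose that the piles of $\chi$ are at mutual distances at least $2\ell$. By \eqref{eq:far}, $Q\le q+o(1)$ everywhere, and $Q=1+o(1)$ on the support of $\chi$. At such times, replacing $Q$ by $q$ in the first term and discarding the second term costs $o(1)$. At other times it costs $O(n)$. By mixing, the expected fraction of such other times in $[0,T\theta]$ tends to zero.

By \eqref{eq:far}, $q$ satisfies the hypothesis of Lemma \ref{lem:block}. Hence \eqref{eq:master} is at most $a_t-\|\zeta\|^2/V^2$, where $a_t\ge0$ and $E\int_0^Ta_t\,dt\to0$. Apply \eqref{eq:max}.
\end{proof}

\subsection{General initial states}

Let $\eta^L$ satisfy the assumptions of the theorem, and fix $n$. For each $i\le n$ with $s_i>0$, keep the $i$-th largest pile in place. Remove all other particles and distribute them as evenly as possible on $n$ sites, chosen at distances of order $L$ from each other and from the piles that were kept. Call the result $\eta^{L,n}$. By \eqref{eq:sep} and \eqref{eq:far}, it is of the type treated in the previous subsection, with limit $s^{(n)}$.

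By \eqref{eq:sep}, the squared seminorm of the removed part tends to $\sum_{i>n}s_i^2\le\rho^2/n$. By \eqref{eq:far}, that of the new piles is at most $\rho^2/n+o(1)$. Thus
\[
\limsup_{L\to\infty}\,[\eta^L-\eta^{L,n}]^2\le4\rho^2/n .
\]
Drive both configurations by the same arrows. Let $\chi^n$ be the process associated with $\eta^{L,n}$, and let $\zeta=\eta-\chi^n$. By Lemma \ref{lem:contr}, \eqref{eq:max} and Proposition \ref{prop:comp}, both
\[
\sup_{t\le T}\,[\zeta(t\theta)]\qquad\text{and}\qquad\frac1{V^2}\int_0^T\|\zeta(t\theta)\|^2dt
\]
tend to zero in probability, as $L\to\infty$ and then $n\to\infty$. For $d\ge3$, $G(0)$ is bounded, so $\|\zeta\|^2/V^2\le C[\zeta]^2+C/V$. In that case $\sup_{t\le T}\|\zeta(t\theta)\|/V$ tends to zero as well.

Ranking is a contraction in $\ell^2$, and $\bb P_{s^{(n)}}\to\bb P_s$. The theorem now follows from \eqref{eq:chiconv} and the approximation theorem for weak convergence \cite[Theorem 3.2]{Bil}. \qed

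\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

Let $\Gamma(u)=\frac16-u(1-u)$ for $u\in[0,1]$, regarded as a function on $\bb T$. It satisfies $\Gamma''=2-2\delta_0$, and its Fourier coefficients are $1/(2\pi^2j^2)$ for $j\ne0$. For a signed measure $\xi$, let
\[
\|\xi\|_{-1}^2:=\iint\Gamma(u-u')\,\xi(du)\,\xi(du').
\]
Together with the total mass, this seminorm metrizes weak convergence of positive measures of bounded mass. In dimension one, $G(x)-L\Gamma(x/L)$ is constant. By Lemma \ref{lem:contr}, for two copies with the same arrows and the same number of particles,
\begin{equation}\label{eq:contr1}
P\big[\sup_{t\ge0}\|\pi^L_t-\tilde\pi^L_t\|^2_{-1}>\delta\big]\le\|\pi_0^L-\tilde\pi^L_0\|_{-1}^2/\delta .
\end{equation}

\subsection{Uniqueness}

\begin{lemma}\label{lem:uniq}
The bound \eqref{eq:contr1} also holds for two solutions $\pi,\tilde\pi$ of the free boundary problem driven by one family of coalescing Brownian motions.
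\end{lemma}

\begin{proof}
Adding atoms of mass zero, we may assume that both solutions use all $n$ paths. Write
\[
\xi=\pi-\tilde\pi=z\,du+\sum_ia_i\delta_{p_i},\qquad z=v-\tilde v,\qquad\psi=\varphi(v)-\varphi(\tilde v),
\]
where the points $p_i$ are distinct. Let $F_M$ be the Fej\'er kernel. Define $Y^M_t$ as $\|\xi_t\|^2_{-1}$, with $\Gamma$ replaced by $\Gamma*F_M$. It depends on finitely many Fourier coefficients of $\xi_t$, so It\^o's formula applies.

We have $(\Gamma*F_M)''=2-2F_M$ and $\xi(\bb T)=0$. The first order terms give
\[
-2\iint F_M(u-u')\,\xi(du)\,\{\xi(du')+\psi(u')du'\},
\]
and the quadratic variation gives $2(F_M(0)-1)\sum_ia_i^2$. The terms containing $F_M(0)$ cancel. Half of the drift of $Y^M$ is thus
\[
-\int(F_M*z)(z+\psi)\,du-\sum_ia_i\,[F_M*(2z+\psi)](p_i)-\sum_{i\ne j}a_ia_jF_M(p_i-p_j)-\sum_ia_i^2 .
\]

The first two terms are bounded uniformly in $M$. By (ii), they converge for almost every time to $-\int z(z+\psi)\,du-\sum_ia_i(2z+\psi)(p_i)$. This is non-positive. Indeed, $z\psi\ge0$. Moreover, if $a_i>0$ then $v(p_i)=\rho_c\ge\tilde v(p_i)$, and the case $a_i<0$ is symmetric.

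Before two paths coalesce, their difference is a Brownian motion killed at $0$. Its expected occupation density at $u$ is at most $C\operatorname{dist}(u,0)$. The expected time integral of the absolute value of the third term is therefore at most $Cn^2\int F_M(u)\operatorname{dist}(u,0)\,du$, which tends to zero.

Letting $M\to\infty$, we obtain $E\|\xi_\tau\|^2_{-1}\le\|\xi_0\|_{-1}^2$ for every bounded stopping time $\tau$. This implies the claim.
\end{proof}

\subsection{A penalized problem}

Fix $\mu$ as in \eqref{eq:mufin} and $0<\epsilon<1/2$. Let $J_\epsilon$ be a smooth probability density supported in $[-\epsilon,\epsilon]$. Given c\`adl\`ag paths $X=(X^1,\dots,X^n)$, consider the system
\begin{equation}\label{eq:pen}
\begin{gathered}
\partial_tv=\tfrac12\partial_u^2\Phi(v)+\sum_i\sigma^i,\qquad \dot m^i=-\int\sigma^i\,du,\\
\sigma^i(t,u)=\epsilon^{-1}m^i_t\,J_\epsilon(u-X^i_t)\,\big(\rho_c-v_t(u)\big),
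\end{gathered}
\end{equation}
with initial data $v_0*J_\epsilon$ and $m^i_0$.

Extend $\varphi$ by constants outside $[0,\rho_c]$, so that $1\le\Phi'\le1+w$. We use the following standard facts on the equation $\partial_tv=\frac12\partial_u^2\Phi(v)+\sigma$ \cite{Vaz}. For smooth initial data and bounded $\sigma$, it has a unique solution with $v\in L^\infty(0,T;H^1)$ and $\partial_tv\in L^2((0,T)\times\bb T)$. Two solutions with the same initial data satisfy $\|v_t-\tilde v_t\|_{L^1}\le\int_0^t\|\sigma-\tilde\sigma\|_{L^1}dr$.

In the formula for $\sigma^i$, truncate $v$ to $[0,\rho_c]$ and $m^i$ to $[0,\rho]$. Picard iteration in $L^1\times\bb R^n$ then solves \eqref{eq:pen}. The truncation is never active, because $\sigma^i\ge0$ and $\sigma^i$ vanishes where $v\ge\rho_c$ or $m^i\le0$. Set
\[
\pi^\epsilon_t[X]:=v_t\,du+\sum_im^i_t\,\delta_{X^i_t}\in\mc M_\rho .
\]
This measure depends only on $X$ up to time $t$. By Gronwall's inequality, the map $X\mapsto\pi^\epsilon[X]$ is continuous for locally uniform convergence.

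Multiply the equation by $\partial_t\Phi(v)$, and then by $v$. Since $\sum_i\iint\sigma^i\,du\,dt\le\rho$, we get, uniformly in $X$,
\begin{equation}\label{eq:reg}
\sup_{t\le T}\|\partial_uv_t\|_{L^2}\le C_{\epsilon,T},\qquad\int_0^\infty\|\partial_uv_t\|^2_{L^2}\,dt\le\rho_c^2+2\rho\rho_c .
\end{equation}
The same bound on $\sigma^i$ gives $\sum_i\iint m^iJ_\epsilon(u-X^i)(\rho_c-v)\,du\,dt\le\epsilon\rho$. Moreover, $|v(u)-v(X^i)|\le\sqrt\epsilon\,\|\partial_uv\|_{L^2}$ on the support of the integrand. Hence
\begin{equation}\label{eq:bdry}
\int_0^T\sum_im^i_t\,\big(\rho_c-v_t(X^i_t)\big)\,dt\le C_T\sqrt\epsilon .
\end{equation}

\subsection{Comparison with the particle system}

Assume that $\pi^L_0\to\mu\in\mc M^{\fin}_\rho$. Let $X^{L,i}$ be the diffusively rescaled path which follows the pile arrows from $\lfloor u_iL\rfloor$. The family $X^L$ converges in law to the coalescing Brownian motions $X$ \cite{Arr}.

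\begin{proposition}\label{prop:comp1}
For all $T,\delta>0$,
\[
\limsup_{L\to\infty}P\Big[\sup_{t\le T}\|\pi^L_t-\pi^\epsilon_t[X^L]\|_{-1}^2>\delta\Big]\le\frac{C_T\sqrt\epsilon}\delta .
\]
\end{proposition}

\begin{proof}
Let $\chi_x=L\sum_im^i\mathbf 1\{X^{L,i}=x/L\}$ and $\zeta=\eta-\chi$. The difference of the two measures is
\[
\xi=\frac1L\sum_x\zeta_x\delta_{x/L}-v\,du .
\]
Its total variation is bounded, and its total mass is $N/L-\rho=o(1)$. The potential $U=\Gamma*\xi$ is therefore uniformly Lipschitz, and $U''=-2\xi+o(1)$. Write $v_x=v(x/L)$ and $g_x=g(\eta_x)$. Below, all errors $o(1)$ are uniform for fixed $\epsilon$ and $T$, by the first bound in \eqref{eq:reg}. We compute the three contributions to the drift of $\|\xi\|^2_{-1}$.

\smallskip\noindent{\it The arrows.} Integrating $U''$ against the function $(1/L-|u-x/L|)_+$ gives
\[
\frac{L^2}2\Big[U\Big(\frac{x+1}L\Big)+U\Big(\frac{x-1}L\Big)-2U\Big(\frac xL\Big)\Big]=-\zeta_x+v_x+o(1).
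\]
Also, $\Gamma(0)-\Gamma(1/L)\le1/L$. Moving $a$ units from $x$ to a uniformly chosen neighbor at rate $L^2$ thus contributes at most $\frac2L\{-a(\zeta_x-v_x+o(1))+a^2\}$. Take $a=\zeta_x$ with weight one, and $a=1$ with weight $g_x$. The terms $\zeta_x^2$ cancel, and the total is at most
\[
\frac2L\sum_x\big\{\zeta_xv_x-\zeta_xg_x+(1+v_x)g_x\big\}+o(1).
\]

\smallskip\noindent{\it The diffusion of $v$.} It contributes
\[
-\int U\,\partial_u^2\Phi(v)\,du=2\int\Phi(v)\,d\xi+o(1)=\frac2L\sum_x(\zeta_x-v_x)\Phi(v_x)+o(1).
\]

\smallskip\noindent{\it The exchange of mass.} It contributes
\[
2\sum_i\int\big[U(X^{L,i})-U(u)\big]\sigma^i(u)\,du\le C\epsilon\sum_i|\dot m^i| .
\]

We add these terms, using $v+\Phi(v)=w-\kappa(v)$ and $\zeta_x(w-g_x)\le\eta_x(w-g_x)$. The drift is at most
\[
\frac2L\sum_xf(\eta_x,v_x)+2\sum_im^i\kappa\big(v(X^{L,i})\big)+C\epsilon\sum_i|\dot m^i|+o(1).
\]
By Lemma \ref{lem:block} with $q=0$, the expected time integral of the positive part of the first term tends to zero. Since $\kappa(v)\le(2+w)(\rho_c-v)$, the integral of the second term is at most $C_T\sqrt\epsilon$, by \eqref{eq:bdry}. That of the third is at most $C\epsilon\rho$. Finally, $\|\xi_0\|_{-1}\to\|v_0-v_0*J_\epsilon\|_{-1}\le C\epsilon$. Apply \eqref{eq:max}.
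\end{proof}

\subsection{Existence and convergence}

Let $\mu\in\mc M_\rho^{\fin}$, and take any sequence with $\pi_0^L\to\mu$. Apply Proposition \ref{prop:comp1} with $\epsilon$ and with $\epsilon'$, and let $L\to\infty$. By continuity of the maps $\pi^\epsilon[\cdot]$,
\[
P\Big[\sup_{t\le T}\|\pi_t^\epsilon[X]-\pi_t^{\epsilon'}[X]\|_{-1}^2>4\delta\Big]\le C_T\,\frac{\sqrt\epsilon+\sqrt{\epsilon'}}\delta .
\]
Hence $\pi^\epsilon[X]$ converges in probability, locally uniformly in time, to a continuous adapted process $\pi$. By Proposition \ref{prop:comp1} and \cite[Theorem 3.2]{Bil}, $\pi^L$ converges in law to $\pi$.

We check that $\pi$ is a solution. Pass to a subsequence along which the convergence is almost sure, and write $v^\epsilon$ for the density in \eqref{eq:pen}. These densities lie in $[0,\rho_c]$, and the atoms sit on a finite set which does not depend on $\epsilon$. Thus (i) holds, the masses of the atoms converge, and $v^\epsilon_t\to v_t$ weakly for every $t$.

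The second bound in \eqref{eq:reg} passes to $v$ by lower semicontinuity. The embedding $H^1(\bb T)\subset C(\bb T)$ is compact, so for each $\gamma>0$ one has $\|z\|_\infty\le\gamma\|z\|_{H^1}+C_\gamma\|z\|_{H^{-1}}$. It follows that
\[
\int_0^T\|v^\epsilon_t-v_t\|^2_\infty\,dt\longrightarrow0 .
\]
Together with \eqref{eq:bdry}, this proves (ii).

By It\^o's formula, $\pi^\epsilon[X]$ satisfies (iii), with initial value $\pi_0^\epsilon$, up to the error
\[
\sum_i\int_0^t\!\!\int\big[h(u)-h(X^i_r)\big]\sigma^i(r,u)\,du\,dr=O(\epsilon).
\]
Every term converges, the stochastic integral by It\^o's isometry and bounded convergence. This proves (iii).

Lemma \ref{lem:uniq} gives pathwise uniqueness. It also shows that $\mu\mapsto\bb Q_\mu$ is uniformly continuous on $\mc M^{\fin}_\rho$, so this map extends continuously to $\mc M_\rho$.

Finally, let $\pi^L_0\to\mu\in\mc M_\rho$. Divide $\bb T$ into finitely many arcs of length at most $1/n$ whose endpoints are not atoms of $\mu$. Move all the particles of each arc to the site nearest to its center. The new empirical measures converge to a measure $\mu^{(n)}\in\mc M_\rho^{\fin}$, and $\mu^{(n)}\to\mu$ as $n\to\infty$. The laws of the corresponding processes converge to $\bb Q_{\mu^{(n)}}$. By \eqref{eq:contr1} and \cite[Theorem 3.2]{Bil}, the law of $\pi^L$ converges to $\bb Q_\mu$. \qed

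\section{Additional properties}\label{sec:add}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
For $d\ge2$ the assumption implies \eqref{eq:sep} and $S^L_0\to0$. Approximate $0\in\Sigma_\rho$ by the point with $n$ coordinates equal to $(\rho-\rho_c)/n$. There $v=\rho_c$, so nothing evaporates. A block $B$ of $\Pi_t$ has mass $(\rho-\rho_c)|B\cap\{1,\dots,n\}|/n$, which converges to $\rho-\rho_c$ times its frequency.

For $d=1$, approximate $\rho\,du$ by $\rho_c\,du+n^{-1}(\rho-\rho_c)\sum_{i\le n}\delta_{i/n}$. The process with $v\equiv\rho_c$ and constant masses $m^i$ satisfies Definition \ref{def:sol}. Let $n\to\infty$.
\end{proof}

\begin{proposition}\label{prop:add}
The families $(\bb P_s)$ and $(\bb Q_\mu)$ are Markov and Feller continuous. From any initial state, at all positive times, the processes belong to $\Sigma_\rho^{\fin}$ and $\mc M_\rho^{\fin}$, respectively. The number of condensates is non-increasing on $(0,\infty)$. It is stochastically bounded by the number of blocks of Kingman's coalescent if $d\ge2$, and by the number of points of Arratia's flow if $d=1$.
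\end{proposition}

\begin{proof}
Consider first initial states in $\Sigma^{\fin}_\rho$ or $\mc M^{\fin}_\rho$. For $d\ge2$ the assertions follow from the construction. For $d=1$ the Markov property follows from pathwise uniqueness. An exhausted atom does not reappear, because the masses in \eqref{eq:pen} decrease.

By Lemmas \ref{lem:limit} and \ref{lem:uniq}, the process from a general state is a limit in probability, uniformly in time, of such processes. All of them can be driven by one Kingman coalescent or by one Arratia flow. The finite-dimensional distributions are thus continuous in the initial state, and the Markov property passes to the limit.

At a positive time the coalescent has finitely many blocks \cite{Kin}, and the flow has finitely many points \cite{Arr}. For each $j$, the states of $\Sigma^{\fin}_\rho$ or $\mc M^{\fin}_\rho$ with at most $j$ condensates form a closed set. This proves the second and the last assertions. The third follows by the Markov property at positive rational times.
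\end{proof}

\end{document}
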